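\documentclass[runningheads,a4paper]{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{\|#1\|_{\mathbb{T}}}
\newcommand{\CVP}{\mathrm{GapCVP}}
\spnewtheorem{fact}{Fact}{\bfseries}{\itshape}

\title{Resolution Is Not Weakly Automatable Unless Lattice Problems
Are Subexponential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Weak Automatability of Resolution}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
It is a long-standing question whether resolution is weakly automatable or,
equivalently, whether Res(2) has feasible interpolation. We give a negative
answer under a worst-case assumption on lattices. If any proof system that
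simulates tree-like resolution is weakly automatable, then the distance from
a point to an $n$-dimensional lattice can be approximated within the
factor~$n$ in deterministic time $2^{O(n^{2/3}\log^2 n)}$. Subexponential time
also follows for every factor $n^{1/2+\varepsilon}$. If learning with errors
is exponentially hard, the known quasi-polynomial algorithm for tree-like
resolution is almost optimal even as a weak automation. The reduction splits
linear constraints by auxiliary variables, as is done for mixed literals in
SMT interpolation, and builds a short proof tree from the resulting partial
interpolants.
\end{abstract}

%----------------------------------------
\section{Introduction}
%----------------------------------------

A proof system is \emph{automatable} if a refutation can be found in time
polynomial in the size of the formula and of its shortest refutation. It is
\emph{weakly automatable} if this is possible when the algorithm may justify
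its answer in some other proof system. The second notion is the relevant one
for a user of a SAT solver, who wants a fast answer whenever a short
resolution refutation exists and does not care about its format.

Resolution is not automatable unless $\mathrm{P}=\mathrm{NP}$~\cite{AM20}.
Whether it is weakly automatable has been open since the work of
Pudl\'ak~\cite{Pud03} and of Atserias and Bonet~\cite{AB04}. The latter show
that this is a question about Craig interpolation: resolution is weakly
automatable exactly if interpolants can be computed efficiently from
refutations in Res(2), the extension of resolution by conjunctions of two
literals.

A hardness proof has to produce formulae that have short refutations in one
case and are \emph{satisfiable} in the other. It must therefore start from a
hard problem with certificates for both answers. The usual candidates come
from algebra and number theory. This is the main obstacle, because resolution
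cannot even add up linear equations efficiently.

In this paper, we overcome the obstacle for lattice problems. We show that if
tree-like resolution, or any stronger system, is weakly automatable, then the
gap closest vector problem with factor $n^{1/2+\varepsilon}$, where
$0<\varepsilon\le1/2$, can be solved in deterministic time
$2^{O(n^{1-2\varepsilon/3}\log^2n)}$ (Theorem~\ref{thm:main}). To our knowledge,
all known algorithms for polynomial factors take time $2^{\Omega(n)}$, and
lattice-based cryptography chooses its parameters on this basis. The same
conclusion follows from efficient interpolation for Res(2)
(Theorem~\ref{thm:itp}). From the exponential hardness of learning with
errors we obtain an almost tight quantitative bound
(Theorem~\ref{thm:lwe}). Some assumption is unavoidable, since every proof
system is automatable if $\mathrm{P}=\mathrm{NP}$.

Our encoding resembles the treatment of mixed literals by Christ, Hoenicke, and
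Nutz~\cite{CHN13}. They \emph{purify} a linear constraint whose variables lie
on both sides of a partition by an auxiliary variable for the one value that
has to cross. A partial interpolant then mentions only the auxiliary variables
of the constraints in the current conflict. They use this to get interpolants
from proofs, whereas we get proofs from interpolants. We write down a
large, redundant system of linear constraints and purify each of them at every
position. If a few of the constraints are in conflict, all partial
interpolants have few variables, and a binary search among them is a small
proof tree. The formula can be written without knowing which constraints these
are.

\subsubsection*{Related Work.}

Kraj\'{\i}\v{c}ek and Pudl\'ak~\cite{KP98} show that extended Frege systems
lack feasible interpolation if RSA is secure. Bonet, Pitassi, and
Raz~\cite{BPR00} extend this to $\mathrm{TC}^0$-Frege using the
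Diffie--Hellman scheme, and Bonet et al.~\cite{BDGMP04} reach Frege systems of
sufficiently large constant depth under a subexponential assumption. Arteche,
Carenini, and Gray~\cite{ACG24} obtain corresponding results from learning
with errors. These arguments exclude weak automatability, but they do not
reach resolution.

Alekhnovich and Razborov~\cite{AR08}, Atserias and M\"uller~\cite{AM20}, and
de~Rezende~\cite{dR21} prove that automating resolution or tree-like
resolution is hard. Their reductions separate short refutations from long
ones in a fixed system. They leave open whether a stronger system is
automatable.

Atserias and Maneva~\cite{AMa11} and Huang and Pitassi~\cite{HP11} reduce
mean-payoff games and simple stochastic games to weakly automating Frege
systems of small depth. The closest result to ours is by Beckmann, Pudl\'ak,
and Thapen~\cite{BPT14}: if resolution is weakly automatable, parity games are
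solvable in polynomial time. Parity games have quasi-polynomial
algorithms~\cite{CJKLS17}, and their hardness is not a standard assumption.
Our assumption is a standard one, and our result already holds for tree-like
resolution.

Resolution itself has feasible interpolation~\cite{Kra97,Pud97}. Atserias,
Bonet, and Esteban~\cite{ABE02} show that Res(2) lacks \emph{monotone}
feasible interpolation. We treat unrestricted circuits.

Several of our tools are borrowed. Certifying distance from a lattice by
Gaussian dual vectors is due to Aharonov and Regev~\cite{AR05}, building on
Banaszczyk~\cite{Ban93}. Hiding a dependency of logarithmic size among many
constraints underlies the cryptosystems of Applebaum, Barak, and
Wigderson~\cite{ABW10} and of Yu and Zhang~\cite{YZ16}. The latter use the same
square-root trade-off as our Section~\ref{sec:lwe}. It is also well known that
formulae with small separators have short refutations, see
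e.\,g.~\cite{AR02}.

%----------------------------------------
\section{Preliminaries}
%----------------------------------------

This section fixes the notation and states the results that we use. Logarithms
are binary. In running times, $\poly$ is a polynomial in the bit length of the
input.

\paragraph*{Proof Systems.}
A proof system is a sound and complete polynomial-time verifier for
refutations of formulae in conjunctive normal form (CNF). We write $s_P(F)$
for the size of a shortest $P$-refutation of~$F$. The system $P$
\emph{simulates} $P'$ if $s_P(F)$ is polynomial in $|F|+s_{P'}(F)$.

A \emph{decision tree for $F$} queries variables and stops when the answers
falsify a clause of~$F$. A decision tree of depth $D$ yields a tree-like
resolution refutation with fewer than $2^{D+1}$ clauses of at most $D$
literals each.

The lines of a Res(2) refutation are disjunctions of \emph{terms}, i.\,e.,
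conjunctions of one or two literals. Besides weakening and the axioms
$l\lor\lnot l$, the rules are $\land$-introduction and cut:
\[
\frac{C\lor l_1\qquad C'\lor l_2}{C\lor C'\lor(l_1\land l_2)}
\qquad\qquad
\frac{C\lor(l_1\land l_2)\qquad C'\lor\lnot l_1\lor\lnot l_2}{C\lor C'}\,.
\]
Resolution is the cut rule with $l_1=l_2$.

\paragraph*{Separators and Interpolants.}
Formally, $P$ is weakly automatable if there are a proof system $P'$ and an
algorithm that finds a $P'$-refutation of every unsatisfiable $F$ in time
polynomial in $|F|+s_P(F)$. A \emph{separator} is an algorithm that, on input
$(F,1^s)$, accepts if $F$ is satisfiable and rejects if $F$ has a tree-like
resolution refutation of size at most~$s$. If $P$ is weakly automatable and
simulates tree-like resolution, there is a polynomial-time separator: run the
search algorithm for the time that such a refutation would guarantee, and
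reject exactly if it returns a valid $P'$-refutation.

Let $A\land B$ be unsatisfiable. A variable is \emph{shared} if it occurs in
both formulae, and \emph{$A$-local} or \emph{$B$-local} otherwise. An
\emph{interpolant} is a Boolean circuit $I$ over the shared variables with
$A\models I$ and $B\land I\models\bot$. A system has \emph{feasible
interpolation} if there is always an interpolant of size polynomial in the
size of $A\land B$ and of its refutation. It has \emph{uniform} feasible
interpolation if an interpolant can be computed from these in polynomial time.

\paragraph*{Lattices.}
A lattice $L\subset\R^n$ is the set of integer combinations of linearly
independent vectors $b_1,\dots,b_{n'}$, where $n'\le n$ is the rank. We write
$b_1^*,\dots,b_{n'}^*$ for the Gram--Schmidt vectors and $\lambda_1(L)$ for the
least Euclidean length of a non-zero vector of $L$. Minkowski's theorem gives
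$\lambda_1(L)\le\sqrt{n'}\,(\prod_i\|b_i^*\|)^{1/n'}$. The dual lattice $L^*$
consists of all $w$ in the span of $L$ with $\ip wv\in\Z$ for all $v\in L$. The
dual basis, taken in reverse order, has the Gram--Schmidt lengths
$1/\|b_{n'}^*\|,\dots,1/\|b_1^*\|$. For $\theta\in\R$, let $\tn\theta$ be the
distance to the nearest integer.

An instance of $\CVP_\gamma$ consists of a basis of a lattice $L\subset\Q^n$ of
rank $n$ and a point $t\in\Q^n$. The task is to distinguish \emph{close}
instances, $\dist(t,L)\le1$, from \emph{far} instances,
$\dist(t,L)>\gamma(n)$. The gap shortest vector problem reduces to this problem
with the same factor and dimension~\cite{GMSS99}.

\begin{fact}[Block Reduction, Schnorr~\cite{Sch87}]\label{fact:svp}
There are a constant $c_0$ and a deterministic algorithm that, given
$2\le\beta\le n$ and a basis of a non-zero lattice $L\subset\Q^n$, finds a
non-zero vector of $L$ of length at most $n^{c_0n/\beta}\lambda_1(L)$ in time
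$2^{O(\beta\log n)}\poly$.
\end{fact}

\begin{fact}[Poisson Summation and {\cite[Lemma~1.5]{Ban93}}]\label{fact:gauss}
Let $\rho(v)=e^{-\pi\|v\|^2}$ and $\rho(V)=\sum_{v\in V}\rho(v)$. For a lattice
$L$ of rank $n'\ge1$ and $t$ in its span,
\[
\frac{\rho(L+t)}{\rho(L)}
=\sum_{w\in L^*}\frac{\rho(w)}{\rho(L^*)}\cos(2\pi\ip wt)\le1 .
\]
If $\dist(t,L)>\sqrt{n'}$, this value is at most
$2(\sqrt{2\pi e}\,e^{-\pi})^{n'}\le0.36$.
\end{fact}

%----------------------------------------
\section{Proof Trees from Partial Interpolants}\label{sec:pur}
%----------------------------------------

All our reductions pass through one kind of constraint system. We define it
first, and then show that purification turns a small conflict into a small
proof tree.

\subsection{Sum Systems}

A \emph{sum system} $S$ has a modulus $q\ge2$, unknowns $x_1,\dots,x_r$ ranging
over a finite non-empty set $X$, and a finite set $Y$ of \emph{rows}. Row $y$
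is the constraint
\[
M_1(y,x_1)+\dots+M_r(y,x_r)\in T(y),
\]
where the functions $M_j\colon Y\times X\to\Z_q$ and the sets
$T(y)\subseteq\Z_q$ are given by tables. The system is \emph{solvable} if some
element of $X^r$ satisfies all rows. A \emph{conflict of size $k$} is a list
of rows $y_1,\dots,y_k$, not necessarily distinct, that have no common
solution.

\subsection{Purification of Mixed Constraints}

Divide the unknowns into $x_1,\dots,x_j$ and $x_{j+1},\dots,x_r$. In the
terminology of~\cite{CHN13} the rows are mixed with respect to this partition.
We purify row $y$ by an auxiliary variable $p_{y,j}$ over $\Z_q$ for the sum of
its first $j$ terms. Doing so for all $j$ replaces the row by
\begin{align}
p_{y,0}&=0, \tag{init}\\
p_{y,j}&=p_{y,j-1}+M_j(y,x_j)\qquad(1\le j\le r), \tag{step}\\
p_{y,r}&\in T(y). \tag{final}
\end{align}
We represent each $x_j$ by $\lceil\log|X|\rceil$ bits and each $p_{y,j}$ by
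$\lceil\log q\rceil$ bits, so that every bit pattern names a value and every
value has a name. The CNF $F_S$ has, for each of these constraints and each
assignment to its bits that violates it, the clause excluding that assignment.
It can be computed in time polynomial in $qr|X||Y|$.

Fix a conflict $y_1,\dots,y_k$. Write
$\vec p_j=(p_{y_1,j},\dots,p_{y_k,j})$ and
$\vec M_j(x)=(M_j(y_1,x),\dots,M_j(y_k,x))$, and define
\[
I_j=\{\vec M_1(x_1)+\dots+\vec M_j(x_j)\mid x_1,\dots,x_j\in X\}
\subseteq\Z_q^k .
\]
Then $I_0=\{\vec0\}$, and
\begin{align}
&\vec u\in I_{j-1}\text{ and }x\in X\quad\text{imply}\quad
  \vec u+\vec M_j(x)\in I_j, \tag{ind}\\
&\vec u\in I_r\quad\text{implies}\quad u_i\notin T(y_i)\text{ for some }i.
  \tag{cont}
\end{align}
Property (ind) holds by definition, and (cont) holds because the rows form a
conflict. Thus $\vec p_j\in I_j$ is a partial interpolant: it follows from the
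constraints up to position $j$ and contradicts the remaining ones. Of the
$|Y|$ auxiliary variables that the two parts share, it mentions at most~$k$.

\begin{lemma}[Purification]\label{lem:pur}
If $S$ is solvable, then $F_S$ is satisfiable. If $S$ has a conflict of size
$k$, then $F_S$ has a decision tree of depth at most
\[
D=k\lceil\log q\rceil\,(\lceil\log r\rceil+2)+\lceil\log|X|\rceil .
\]
\end{lemma}

\begin{proof}
A solution together with its partial sums satisfies $F_S$.

Given a conflict, the tree first queries $\vec p_0$ and $\vec p_r$. It stops if
(init) or (final) is violated for one of the $k$ rows. Otherwise
$\vec p_0\in I_0$, and $\vec p_r\notin I_r$ by (cont). The tree now keeps two
positions $j'<j''$ with $\vec p_{j'}\in I_{j'}$ and
$\vec p_{j''}\notin I_{j''}$. It queries the vector at the midpoint and
replaces one of the two positions by the midpoint. After at most
$\lceil\log r\rceil$ rounds it has found $j$ with $\vec p_{j-1}\in I_{j-1}$ and
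$\vec p_j\notin I_j$. Finally it queries~$x_j$. By (ind) we have
$\vec p_j\ne\vec p_{j-1}+\vec M_j(x_j)$. Hence (step) is violated for some row
$y_i$, and all bits of this constraint have been queried.\qed
\end{proof}

Consequently, one call to a separator distinguishes solvable systems from
systems with a conflict of size $k$. The input of this call has length
\begin{equation}\label{eq:N}
N=(qr\,|X|\,|Y|\,2^D)^{O(1)}
\end{equation}
and can be written down in time $N^{O(1)}$. Note that $D$ does not depend on
$|Y|$, whereas an exhaustive search for the conflict has $|Y|^k$ candidates.

\subsection{Example}

Let $q=7$ and $X=\{0,1\}$, and suppose that $S$ contains the rows
\[
x_1+2x_2+3x_3\equiv0,\qquad 6x_2+5x_3\equiv5 .
\]
Each of them is solvable. Their sum $x_1+x_2+x_3\equiv5$ is not, because its
coefficients are too small to reach the right-hand side. The partial
interpolants are
\begin{gather*}
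I_1=\{(0,0),(1,0)\},\qquad I_2=I_1\cup\{(2,6),(3,6)\},\\
I_3=I_2\cup\{(3,5),(4,5),(5,4),(6,4)\}.
\end{gather*}
Suppose the tree receives $\vec p_0=(0,0)$, $\vec p_3=(0,5)$, and
$\vec p_2=(2,6)\in I_2$. It then queries $x_3$ and finds a violation of
(step) for either answer. The other rows of $S$ play no role. The conflicts in
the next two sections are of this kind: a few rows add up to a constraint with
small coefficients.

%----------------------------------------
\section{The Closest Vector Problem}\label{sec:cvp}
%----------------------------------------

If $t=v+e$ with $v\in L$, then every dual vector $y$ gives a constraint
$\ip ye\equiv\ip yt\pmod1$ on the error $e$. For a far instance, a few short
dual vectors exclude all short errors. We cannot compute these vectors.
However, we can list subexponentially many longer dual vectors such that every
short one is a sum of few of them. This list will be the set of rows.

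\subsection{Preparing the Basis}

The length of the list depends on the spread of the Gram--Schmidt lengths. We
bound the spread by standard basis reduction arguments.

\begin{lemma}[Balanced Basis]\label{lem:basis}
For $2\le\beta\le n$ one can compute an integer $R\ge n$ with
$\log R=O((n/\beta)\log^2n)$ such that the following can be done in time
$2^{O(\beta\log n)}\poly$. Given a lattice $L_0\subset\Q^n$ of rank $n$ and
$t_0\in\Q^n$, either report correctly that $\dist(t_0,L_0)>1$, or return a
basis of a lattice $L\subset\Q^n$ and a rational point $t$ in its span such
that
\begin{enumerate}
\item[(i)] all Gram--Schmidt lengths of the basis lie in $[1/R,R]$,
\item[(ii)] $\dist(t_0,L_0)\le1$ implies $\dist(t,L)\le1$, and
\item[(iii)] $\dist(t,L)^2\ge\dist(t_0,L_0)^2-n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first reduce the basis and then trim it at both ends.

\paragraph{Reduction.}
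Let $\Gamma=n^{c_0n/\beta}$. Given $b_1,\dots,b_{i-1}$, let $\pi_i$ be the
projection orthogonal to them. Apply Fact~\ref{fact:svp} to $\pi_i(L_0)$,
divide the result by an integer to make it primitive, and lift it to a vector
$b_i\in L_0$ that is size-reduced against $b_1,\dots,b_{i-1}$. This yields a
basis of $L_0$ with $\|b_i^*\|\le\Gamma\lambda_1(\pi_i(L_0))$. Each $b_i$ is a
lattice vector at most $n\Gamma$ times as long as the longest input vector, so
all numbers have polynomial length.

Put $g_i=\log\|b_i^*\|$ and $h=\log(\Gamma\sqrt n)$. Fix $j$, and for $i\le j$
let $\mu_i$ be the mean of $g_i,\dots,g_j$. Minkowski's theorem for the
sublattice generated by $\pi_i(b_i),\dots,\pi_i(b_j)$ gives $g_i\le h+\mu_i$.
For $i<j$ we have $(j-i+1)\mu_i=g_i+(j-i)\mu_{i+1}$, and hence
$\mu_i\le\mu_{i+1}+h/(j-i)$. Summing up and using $\mu_j=g_j$, we get
$g_i\le g_j+h(2+\ln n)$. So there is an $R$ of the stated size with
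\begin{equation}\label{eq:decay}
\|b_i^*\|\le(R/2)\,\|b_j^*\|\qquad\text{for all }i\le j .
\end{equation}

\paragraph{Trimming the end.}
Start with $(L,t)=(L_0,t_0)$, and repeat the following while the last basis
vector $b$ has $\|b^*\|>2$. Let $L'$ be generated by the other basis vectors,
so that $L$ is the union of the layers $L'+sb$, $s\in\Z$. Choose $s$ such that
the affine hull of the layer is nearest to $t$. Write $t-sb=t'+v$ with $t'$ in
the span of $L'$ and $v$ orthogonal to it. All other layers have distance
greater than $1$ from $t$. If $\|v\|>1$, then $\dist(t,L)>1$, and we report
this. Otherwise replace $(L,t)$ by $(L',t')$. We have
$\dist(t,L)^2\le\dist(t',L')^2+\|v\|^2$, with equality if $\dist(t,L)\le1$.
These are steps of the nearest plane algorithm and take polynomial time.

\paragraph{Trimming the beginning.}
While the first basis vector $b$ has $\|b\|<1$, project $L$ and $t$
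orthogonally to $b$. This does not increase the distance, and it decreases the
squared distance by at most $1/4$.

\medskip
There are at most $n$ trimming steps. Each preserves $\dist(t,L)\le1$ and
decreases the squared distance by at most $1$. This shows (ii), (iii), and the
correctness of the report. The remaining Gram--Schmidt vectors are unchanged.
If there are any, the first has length at least $1$ and the last has length at
most $2$. So (i) follows from~\eqref{eq:decay}.\qed
\end{proof}

\subsection{Dual Vectors}

The next lemma provides the rows of the sum system.

\begin{lemma}[Sparse Sums]\label{lem:sparse}
Let $\Lambda\subset\Q^n$ be a lattice given by a basis with Gram--Schmidt
lengths in $[1/R,R]$, and let $1\le\kappa\le n$ be an integer. Put
$H=\kappa(2\kappa R^2+1)^{\lceil n/\kappa\rceil}$. In time $H\cdot\poly$ one can
list at most $H$ vectors of $\Lambda$, each of length at most $n^{3/2}R$, such
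that every $w\in\Lambda$ with $\|w\|\le R$ is a sum of $\kappa$ vectors from
the list.
\end{lemma}

\begin{proof}
Let $d_1,d_2,\dots$ be the basis, and write vectors as
$v=\sum_l\nu_l(v)\,d_l^*$. Split the indices into $\kappa$ consecutive, possibly
empty blocks of at most $\lceil n/\kappa\rceil$ indices. Let $Y_i$ be the set of
all $y\in\Lambda$ with
\begin{align*}
\nu_l(y)&\in[-\tfrac12,\tfrac12)&&\text{for $l$ before block $i$,}\\
|\nu_l(y)|\,\|d_l^*\|&\le\kappa R&&\text{for $l$ in block $i$,}\\
\nu_l(y)&=0&&\text{for $l$ after block $i$.}
\end{align*}
The list is $Y_1\cup\dots\cup Y_\kappa$. Its vectors have length at most
$\sqrt n\,\kappa R$. If $y=\sum_lz_ld_l$, then $\nu_l(y)-z_l$ depends only on
the coefficients with index greater than $l$. So we can enumerate $Y_i$ by
choosing the integers $z_l$ from the last to the first. There is one choice
for $l$ outside block $i$, and there are at most $2\kappa R^2+1$ choices inside.

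To decompose $w$, we go through $i=\kappa,\dots,1$ and keep a remainder
$v\in\Lambda$, initially $w$. The invariant is that $\nu_l(v)=0$ after block $i$
and $|\nu_l(v)|\,\|d_l^*\|\le(\kappa-i+1)R$ for all $l$. Size-reducing $v$
against the basis vectors before block $i$ gives a vector $y\in Y_i$ with
$\nu_l(y)=\nu_l(v)$ in and after block $i$. Replace $v$ by $v-y$. This clears
block $i$ and changes each earlier Gram--Schmidt component by at most $R/2$ in
length, so the invariant holds for $i-1$. At the end $v=0$.\qed
\end{proof}

The conflict comes from the following variant of the certificate of Aharonov
and Regev~\cite{AR05}. It uses fewer vectors at the price of a larger gap.

\begin{lemma}[Dual Certificate]\label{lem:dual}
Let $L\subset\R^n$ be a lattice, $t$ a point in its span with
$\dist(t,L)>\Delta>0$, and $1\le\ell\le n$. There are $w_1,\dots,w_\ell\in L^*$
such that the matrix $W$ with these rows has operator norm
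$\|W\|\le4n/\Delta$ and
\[
\sum_{i=1}^{\ell}\tn{\ip{w_i}t}^2\ge\ell/40 .
\]
\end{lemma}

\begin{proof}
By scaling we may assume $\Delta=\sqrt n$. Draw the $w_i$ independently, taking
$w\in L^*$ with probability $\rho(w)/\rho(L^*)$.

\paragraph{The norm.}
For $u$ in the span of $L$, completing the square and applying
Fact~\ref{fact:gauss} to $L^*$ gives
\[
\E\,e^{2\pi\ip wu}=e^{\pi\|u\|^2}\rho(L^*-u)/\rho(L^*)\le e^{\pi\|u\|^2}.
\]
For unit vectors $u$ in the span of $L$ and $v\in\R^\ell$, independence yields
$\E\,e^{2\pi s\,v^{T}Wu}\le e^{\pi s^2}$. Markov's inequality with $s=2\sqrt n$
gives $\Pr[v^TWu\ge2\sqrt n]\le e^{-4\pi n}$. Both unit spheres have
$\frac14$-nets with at most $9^n$ points, and $\|W\|$ is at most twice the
maximum of $v^TWu$ over these nets. Thus $\|W\|>4\sqrt n$ has probability at
most $(81e^{-4\pi})^n<0.001$.

\paragraph{The sum.}
Let $Z=\frac1\ell\sum_i(1-\cos(2\pi\ip{w_i}t))$. Then $0\le Z\le2$, and
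$\E Z\ge0.64$ by Fact~\ref{fact:gauss}. Hence $Z>1/2$ has probability at least
$0.07$. Since $1-\cos(2\pi\theta)\le20\tn\theta^2$, this event implies the
claimed inequality. So both claims hold together with positive
probability.\qed
\end{proof}

\subsection{The Reduction}

We now combine the three lemmas.

\begin{theorem}[Reduction]\label{thm:red}
Fix a rational $\varepsilon\in(0,\frac12]$, and let
$\gamma=n^{1/2+\varepsilon}$ and $\beta=\lceil n^{1-2\varepsilon/3}\rceil$. For
all sufficiently large $n$, an instance of $\CVP_\gamma$ can be mapped in
deterministic time $2^{O(\beta\log^2n)}\poly$ to a sum system with
\[
r=n,\qquad q=60n^2,\qquad |X|,\,|Y|\le2^{O(\beta\log^2n)} .
\]
The system is solvable if the instance is close, and it has a conflict of size
$k=O(\beta)$ if the instance is far. The numbers $|X|$, $|Y|$, and $k$ depend
only on $n$ and~$\varepsilon$.
\end{theorem}

\begin{proof}
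Put $\ell=\lceil40000\,n^{1-2\varepsilon}\rceil$,
$\kappa=\lceil n^{4\varepsilon/3}\rceil$, and $k=\ell\kappa+1$. For large $n$ we
have $\ell,\kappa\le n$, and
\[
\gamma\ge200n/\sqrt\ell\ge200\sqrt n,\qquad k=O(\beta),\qquad
n^2/(\kappa\beta)\le\beta .
\]
Apply Lemma~\ref{lem:basis}. If it reports that the instance is not close,
output a system with the parameters given below in which all $T(y)$ are empty.
Otherwise we obtain $L$ and $t$. The reversed dual basis also has
Gram--Schmidt lengths in $[1/R,R]$, so Lemma~\ref{lem:sparse} applies to
$\Lambda=L^*$.

Let $K=qnR$, and let $X$ be the set of multiples of $1/K$ in $[-1,1]$. Every
vector $y=(y^{(1)},\dots,y^{(n)})$ in the list gives a row with
\[
M_j(y,x)=\lfloor q\,y^{(j)}x\rfloor\bmod q,\qquad
T(y)=\{u\in\Z_q\mid\tn{u/q-\ip yt}\le2n/q\}.
\]
For $\vec x\in X^n$, the left-hand side of this row, divided by $q$, differs
from $\ip y{\vec x}$ by at most $n/q$ modulo $1$. We add the \emph{norm row}
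\[
\lfloor nx_1^2\rfloor+\dots+\lfloor nx_n^2\rfloor\in\{0,\dots,n\}.
\]
Its left-hand side is at most $n^2<q$ and does not wrap around. So the norm
row follows from $\|\vec x\|\le1$ and implies $\|\vec x\|\le\sqrt2$. By
repeating rows we make $|Y|=H+1$. Then
$\log|Y|=O((n/\kappa)\log R)=O(\beta\log^2n)$, and $\log|X|=O(\log R)$ obeys
the same bound. The running time follows.

\paragraph{Close instances.}
By Lemma~\ref{lem:basis}(ii), $t=v+e$ with $v\in L$ and $\|e\|\le1$. Round the
coordinates of $e$ towards zero to get $\vec x\in X^n$. Then
$\|\vec x\|\le1$, so the norm row holds. For $y$ in the list,
$\ip ye\equiv\ip yt\pmod1$ and
\[
|\ip y{\vec x-e}|\le n^{3/2}R\cdot\sqrt n/K=n/q .
\]
With the rounding error $n/q$ of the row, this shows that row $y$ holds.

\paragraph{Far instances.}
By Lemma~\ref{lem:basis}(iii), $\dist(t,L)^2>\gamma^2-n\ge\gamma^2/4$.
Lemma~\ref{lem:dual} with $\Delta=\gamma/2$ gives $w_1,\dots,w_\ell$ with
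$\|W\|\le8n/\gamma\le\sqrt\ell/25$. In particular $\|w_i\|\le R$, so each $w_i$
is a sum of $\kappa$ vectors from the list. We claim that these $\ell\kappa$
rows and the norm row form a conflict.

Suppose $\vec x$ satisfies them. For each of the $\ell\kappa$ rows $y$ we get
$\tn{\ip y{\vec x}-\ip yt}\le3n/q$. Adding $\kappa$ of these bounds gives
\[
\tn{\ip{w_i}t}\le|\ip{w_i}{\vec x}|+3n\kappa/q\le|\ip{w_i}{\vec x}|+1/20 .
\]
Taking Euclidean norms over $i$ and using $\|\vec x\|\le\sqrt2$, we obtain
\[
0.15\sqrt\ell<\sqrt{\ell/40}\le\|W\vec x\|+\sqrt\ell/20
\le\left(\frac{\sqrt2}{25}+\frac1{20}\right)\sqrt\ell<0.11\sqrt\ell,
\]
a contradiction.\qed
\end{proof}

\begin{theorem}[Weak Automatability]\label{thm:main}
Suppose that some proof system that simulates tree-like resolution is weakly
automatable. Then, for every rational $\varepsilon\in(0,\frac12]$, the problem
$\CVP_{n^{1/2+\varepsilon}}$ can be solved in deterministic time
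\[
2^{O(n^{1-2\varepsilon/3}\log^2n)}\,\poly .
\]
The same holds for the gap shortest vector problem.
\end{theorem}

\begin{proof}
There is a polynomial-time separator. Instances of bounded dimension can be
solved exactly in polynomial time. For the others, apply
Theorem~\ref{thm:red} and Lemma~\ref{lem:pur}. Since $k=O(\beta)$ and
$\log q,\log r=O(\log n)$, we have $D=O(\beta\log^2n)$. By~\eqref{eq:N}, the
separator is called on an input of length $2^{O(\beta\log^2n)}$. It accepts for
close instances and rejects for far ones. The last statement follows
from~\cite{GMSS99}.\qed
\end{proof}

A larger factor only makes the gap problems easier. Hence we get the following
form of the result.

\begin{corollary}
Assume that, for some constant $c>1/2$, the gap closest vector problem or the
gap shortest vector problem with factor $n^c$ has no deterministic algorithm
with running time $2^{O(n^{1-\delta})}\poly$ for any $\delta>0$. Then no proof
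system that simulates tree-like resolution is weakly automatable.
\end{corollary}

This covers tree-like, regular, and general resolution, Res(2), and cutting
planes. It also covers Nullstellensatz, polynomial calculus, Sherali--Adams,
and sums of squares, when these have variables for negated literals and are
measured by size.

%----------------------------------------
\section{Learning with Errors}\label{sec:lwe}
%----------------------------------------

Beame and Pitassi~\cite{BP96} automate tree-like resolution in
quasi-polynomial time, which gives a separator with running time
$N^{O(\log N)}$. In this section we show that this is almost optimal. The
lattices that arise from learning with errors (LWE) need no basis reduction,
so the exponent $2/3$ drops to $1/2$.

Let $q=n^{O(1)}$ be a prime and $m=\lfloor n\log q\rfloor+1$, and assume
$q\ge8m$. The decision problem LWE~\cite{Reg09} asks to distinguish
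$(G,Gs+e)$ from $(G,t)$. Here $G\in\Z_q^{m\times n}$, $s\in\Z_q^n$, and
$t\in\Z_q^m$ are uniform, and $e\in\Z^m$ is noise. We allow any noise
distribution with $\|e\|_\infty\le q/(8m)$ with probability $1-o(1)$. An
example is the usual choice of $q\approx n^2$ and Gaussian noise of width
$3\sqrt n$, for which the best algorithms known to us take time
$2^{\Omega(n)}$.

\begin{theorem}[Almost Tight Bound]\label{thm:lwe}
A separator with non-decreasing running time $\tau$ yields a distinguisher for
LWE with advantage at least $\frac12-o(1)$ and running time
$N^{O(1)}+\tau(N)$, where $N=2^{O(\sqrt n\log^2n)}$. In particular, if no such
distinguisher runs in time $2^{o(n)}$, then no separator runs in time
\[
N^{o(\log N/(\log\log N)^4)} .
\]
\end{theorem}

\begin{proof}
Let $(G,t)$ be the input and $k=\lceil\sqrt n\rceil$. Compute a basis of
$\{y\in\Z_q^m\mid y^TG=0\}$ and split it into $k$ groups of at most
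$\lceil m/k\rceil$ vectors. Let $Y$ be the union of the spans of the groups. Let
$r=m$, let $X$ be the set of integers of absolute value at most $q/(8m)$, and
let row $y$ be the constraint $\ip y{\vec x}=\ip yt$ in $\Z_q$. Both $\log|Y|$
and $D$ are $O(\sqrt n\log^2n)$, so~\eqref{eq:N} gives the bound on $N$. The
distinguisher returns the answer of the separator.

\paragraph{Noisy inputs.}
If $t=Gs+e$ with $\|e\|_\infty\le q/(8m)$, then $e$ solves the system. So the
separator accepts with probability $1-o(1)$.

\paragraph{Uniform inputs.}
Since $2^m>q^n$, two different subsets of the rows of $G$ have the same sum.
Hence there is a non-zero $w\in\{-1,0,1\}^m$, depending only on $G$, with
$w^TG=0$. It is a sum of $k$ elements of $Y$. If $\vec x\in X^m$ satisfies
these $k$ rows, then $\ip wt\equiv\ip w{\vec x}\in[-q/8,q/8]$. But $\ip wt$ is
uniform in $\Z_q$, so it lies in this interval with probability at most
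$1/4+1/q\le1/2$. Otherwise the $k$ rows form a conflict, and the separator
rejects.

\medskip
The last claim follows from $(\log N)^2/(\log\log N)^4=O(n)$.\qed
\end{proof}

%----------------------------------------
\section{Interpolation for Res(2)}\label{sec:itp}
%----------------------------------------

By~\cite{AB04}, Theorem~\ref{thm:main} carries over to interpolation for
Res(2). We give a direct proof. It covers circuits as well, and it shows that
very simple mixed literals already cause the hardness.

\subsection{The Interpolation Problem}

Fix $q,r,k,X,Y$. Below, $i$ ranges over $1,\dots,k$, and $x\in X$, $y\in Y$,
$u,d\in\Z_q$, $\vec u,\vec d\in\Z_q^k$. All variables are Boolean. The shared
variables describe a sum system: $z_{y,j,x,d}$ stands for $M_j(y,x)=d$, and
$z'_{y,u}$ for $u\in T(y)$.

The formula $A$ says that the system is solvable. Its local variable $a_{j,x}$
stands for $x_j=x$, and $p_{y,j,u}$ for $p_{y,j}=u$. For $1\le j\le r$, the
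clauses are
\begin{align}
&\textstyle\bigvee_xa_{j,x}\tag{A1}\\
&p_{y,0,0}\tag{A2}\\
&\lnot p_{y,j-1,u}\lor\lnot a_{j,x}\lor\lnot z_{y,j,x,d}\lor p_{y,j,u+d}
  \tag{A3}\\
&\lnot p_{y,r,u}\lor z'_{y,u}.\tag{A4}
\end{align}
The formula $B$ says that there is a conflict of size $k$. Its local variable
$b_{i,y}$ stands for $y_i=y$. The variables $g$ and $g'$ copy the tables of the
chosen rows, and $h_{j,\vec u}$ stands for $\vec u\in I_j$. The clauses are
\begin{align}
&\textstyle\bigvee_yb_{i,y}\tag{B1}\\
&\textstyle\bigvee_dg_{i,j,x,d}\tag{B2}\\
&\lnot b_{i,y}\lor\lnot g_{i,j,x,d}\lor z_{y,j,x,d}\tag{B3}\\
&\lnot b_{i,y}\lor\lnot z'_{y,u}\lor g'_{i,u}\tag{B4}\\
&h_{0,\vec0}\tag{B5}\\
&\textstyle\lnot h_{j-1,\vec u}\lor\bigvee_i\lnot g_{i,j,x,d_i}
  \lor h_{j,\vec u+\vec d}\tag{B6}\\
&\textstyle\lnot h_{r,\vec u}\lor\bigvee_i\lnot g'_{i,u_i}.\tag{B7}
\end{align}
Let the shared variables describe a system $S$. If $S$ is solvable, the
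intended assignment satisfies $A$. If $S$ has a conflict of size $k$, the
intended assignment satisfies $B$, where (B6) and (B7) are (ind) and (cont).
So every interpolant is true in the first case and false in the second.

\subsection{Pivoting of Mixed Terms}

\begin{lemma}\label{lem:res2}
A Res(2) refutation of $A\land B$ can be constructed in time polynomial in
$r|X||Y|q^k$. All its terms with two literals have the form
$b_{i,y}\land\lnot p_{y,j,u}$.
\end{lemma}

\begin{proof}
Let $U_{i,j,u}=\bigvee_y(b_{i,y}\land\lnot p_{y,j,u})$. For $j=r,\dots,0$ and all
$\vec u$ we derive
\[
C_{j,\vec u}=\lnot h_{j,\vec u}\lor\bigvee_iU_{i,j,u_i}.
\]

\paragraph{Case $j=r$.}
Resolving (A4) with (B4) gives
$\lnot b_{i,y}\lor\lnot p_{y,r,u}\lor g'_{i,u}$. An $\land$-introduction with the
axiom $\lnot b_{i,y}\lor b_{i,y}$ turns this into
$\lnot b_{i,y}\lor(b_{i,y}\land\lnot p_{y,r,u})\lor g'_{i,u}$. Resolving these
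lines for all $y$ with (B1) gives $U_{i,r,u}\lor g'_{i,u}$. Then $k$ resolution
steps with (B7) give $C_{r,\vec u}$.

\paragraph{From $j$ to $j-1$.}
In the same way, (A3), (B3), and one $\land$-introduction give
\[
(\lnot b_{i,y}\lor p_{y,j,u+d})\lor(b_{i,y}\land\lnot p_{y,j-1,u})
\lor\lnot a_{j,x}\lor\lnot g_{i,j,x,d}. \tag{$*$}
\]
Fix $\vec u$, $x$, and $\vec d$. For all $i$ and $y$, cut the term
$b_{i,y}\land\lnot p_{y,j,u_i+d_i}$ of $C_{j,\vec u+\vec d}$ against the first
two literals of $(*)$ with $u=u_i$ and $d=d_i$. Resolving the result with (B6)
yields
\[
C_{j-1,\vec u}\lor\lnot a_{j,x}\lor\bigvee_i\lnot g_{i,j,x,d_i}.
\]
We have this line for every $\vec d$. So the literals $\lnot g_{i,j,x,d_i}$ can
be removed with (B2), for $i=k,\dots,1$ in turn. This gives
$C_{j-1,\vec u}\lor\lnot a_{j,x}$ for every $x$, and (A1) gives
$C_{j-1,\vec u}$.

\paragraph{Contradiction.}
Resolve $C_{0,\vec0}$ with (B5). Cut each remaining term against
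$\lnot b_{i,y}\lor p_{y,0,0}$, which is a weakening of (A2). The result is the
empty disjunction.

\medskip
The refutation has $O(rk|X||Y|q^{2k})$ lines with $O(k|Y|+|X|+q)$ terms
each.\qed
\end{proof}

\begin{theorem}[Feasible Interpolation]\label{thm:itp}
If Res(2) has feasible interpolation, then for every rational
$\varepsilon\in(0,\frac12]$ the problem $\CVP_{n^{1/2+\varepsilon}}$ has circuits
of size $2^{O(n^{1-2\varepsilon/3}\log^2n)}\poly$. If Res(2) has uniform
feasible interpolation, the same bound holds for deterministic time.
\end{theorem}

\begin{proof}
Take $A$ and $B$ for the parameters of Theorem~\ref{thm:red}, which depend only
on $n$ and $\varepsilon$. By Lemma~\ref{lem:res2}, there is an interpolant of
size $2^{O(\beta\log^2n)}$, and in the uniform case it can be computed within
such a time bound. Evaluate it on the tables produced by
Theorem~\ref{thm:red}. The result is true for close instances and false for
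far ones. The reduction is deterministic, so it has circuits of size
polynomial in its running time.\qed
\end{proof}

The circuit bound extends to every system that simulates Res(2). One example
is the proof format of an SMT solver for linear integer arithmetic, provided
derived clauses may be reused. Read each Boolean variable as an integer
between $0$ and $1$. The term $b\land\lnot p$ becomes the mixed literal
$p-b\le-1$. The three clauses that relate it to $b\ge1$ and $p\le0$ follow from
theory lemmas and the bounds. With them, each $\land$-introduction and each cut
takes a constant number of resolution steps. Quantifier-free formulae of
linear arithmetic can be evaluated in polynomial time. Hence, unless the
circuits of Theorem~\ref{thm:itp} exist, such proofs do not always have
quantifier-free interpolants of polynomial size.

%----------------------------------------
\section{Conclusion and Future Work}
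%----------------------------------------

We showed that resolution is not weakly automatable and that Res(2) lacks
feasible interpolation, unless lattice problems with polynomial approximation
factors have subexponential algorithms or circuits, respectively. The proof
has two parts. A redundant list of dual vectors turns a certificate of
distance into a small conflict. Purification then turns the conflict into a
small proof tree, without the reduction having to find it.

Our formulae have tree-like refutations, so the method gives only
quasi-polynomial lower bounds and needs an assumption of subexponential
hardness. For tree-like resolution, Theorem~\ref{thm:lwe} determines the
exponent up to a power of $\log\log N$. For general resolution, we leave open
whether quasi-polynomial weak automatability can be excluded, and whether an
assumption of polynomial hardness suffices.

\end{document}
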